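\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\one}{\mathbf 1}
\newcommand{\med}{\operatorname{med}}

\title{Overlapping medians and the cost of confidence\\ in distribution testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard way to reduce the error probability of a test or an estimator to $e^{-t}$ is to take a majority vote or a median over disjoint samples. This multiplies the sample size by $t$. We determine the best general replacement for this factor in distribution testing. For every label-invariant property the factor $\sqrt t$ suffices, at the price of halving the distance parameter $\eps$ and adding $O(t/\eps^2)$ observations. For an arbitrary property on $K$ symbols the same bound holds with $t\sqrt{\log K}$ in place of $t$. Both statements are sharp up to absolute constants. The starting point is a deviation inequality for the geometric median of estimators computed on overlapping subsamples. Applications include the sample complexity of testing monotonicity at all confidence levels when $\eps\ge K^{-1/7}$.
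\end{abstract}

\section{Introduction}

Let $\Pi$ be a set of distributions (a \emph{property}) on an alphabet of $K$ symbols. Denote by $n_\Pi(\eps,\delta)$ the number of i.i.d.\ observations from $P$ needed to decide, with error probability at most $\delta$, whether $P\in\Pi$ or $P$ is at total variation distance more than $\eps$ from $\Pi$. Does the inequality
\begin{equation}\label{eq:question}
n_\Pi(\eps,e^{-t})\le C\Bigl(n_\Pi(\eps/2,1/3)\sqrt t+\frac{t}{\eps^2}\Bigr),\qquad t\ge1,
\end{equation}
hold with an absolute constant $C$? If it can fail, what should take the place of $\sqrt t$?

A majority vote over independent repetitions gives the factor $t$. Its counterpart in estimation is the median of independent estimators \cite{NY,AMS}, which Minsker \cite{M15} extended to Banach spaces by means of the geometric median. For a few problems the factor $t$ is known to be wasteful. Following work of Huang and Meyn \cite{HM}, Diakonikolas, Gouleakis, Peebles and Price \cite{DGPP} proved that the complexity of testing uniformity is of order
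\begin{equation}\label{eq:nstar}
n_*(K,\eps,t):=\frac{\sqrt{Kt}+t}{\eps^2}.
\end{equation}
In particular, nothing better than \eqref{eq:question} can hold in general. Closeness and independence testing were settled in \cite{DGKPP}. These results come from the analysis of statistics designed for each problem. The authors of \cite{DGPP} asked when the factor $t$ is the best possible, and singled out as an open problem the design of a general technique giving sample-optimal tests at high confidence for a wide range of properties.

We give such a technique and show that its general guarantee cannot be improved. Call $\Pi$ \emph{label-invariant} if it is closed under permutations of the alphabet. Our results are as follows.
\begin{enumerate}
\item[(1)] Inequality \eqref{eq:question} holds for every label-invariant property (Theorem \ref{th:test}).
\item[(2)] For an arbitrary property it holds when $t$ is replaced by $t\sqrt{\log K}$ on the right-hand side. The multiplicative cost is then $\sqrt t\,(\log K)^{1/4}$ (Theorem \ref{th:test}).
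\item[(3)] The quantity $t\sqrt{\log K}$ cannot be replaced by one of smaller order (Theorem \ref{th:lower}). So \eqref{eq:question} is false in general.
\end{enumerate}

The method grows out of the argument in \cite{M15}. There, a deterministic lemma shows that the median fails only if a fixed fraction of the individual estimators fail, and independence serves only to control this fraction. We let the subsamples overlap, so that the fraction becomes a $U$-statistic. Suppose that the base procedure uses $m$ of the $n$ observations and remains valid near the true distribution. We show that the exponent $n/m$ then improves to $(n/m)^2$, up to a limit set by the size of the neighborhood. This handles estimation (Theorem \ref{th:median}) and the alternative hypothesis of a test. The null hypothesis needs a second argument, because a test for $\Pi$ may reject distributions very close to $\Pi$. We show that even a sample conditioned on an event of probability $e^{-t}$ can be thinned to an exact i.i.d.\ sample with $O(t)$ points missing. The cost of guessing the missing points explains the difference between (1) and (2).

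Medians and votes over overlapping subsamples have been studied before, for example in \cite{LCB,M22,QYLY}. For a general base procedure the standard tool is Hoeffding's inequality for $U$-statistics \cite{H}, whose exponent is $n/m$. Our tail bound combines two known ideas. One is to study the sample conditioned on the bad event, as in Csisz\'ar \cite{Cs}. The other is the ``pinning'' or ``correlation rounding'' argument \cite{Mo,RT}, which also underlies information-theoretic proofs of finite de Finetti theorems \cite{BGK}. Closest in technique is the work of Blanc, Lange, Malik and Tan \cite{BLMT} and of Blanc and Valiant \cite{BV}. They use subsampling, together with pinning in the latter paper, to reduce adaptive contamination to oblivious contamination at a polynomial cost in the sample size.

\section{Geometric median and exchangeable samples}

Throughout, $\X$ is a standard Borel space, $D(Q\|P)$ is the Kullback--Leibler divergence, and $\TV(P,Q)=\sup_A|P(A)-Q(A)|$. Pinsker's inequality states that $\TV\le\sqrt{D/2}$. We write $Q^m\varphi$ for the integral of $\varphi$ with respect to the product measure $Q^m$, and $[N]=\{1,\dots,N\}$. The letters $c,C$ denote positive absolute constants which may change between occurrences.

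Let $\mathbb B$ be a separable reflexive Banach space. A geometric median $\med(z_1,\dots,z_k)$ of points of $\mathbb B$ is a minimizer of $y\mapsto\sum_j\|y-z_j\|$.

\begin{lemma}[{\cite[Lemma 2.1]{M15}}]\label{lem:median}
Let $0<\alpha<1/2$, $\eps>0$ and $C_\alpha=2(1-\alpha)/(1-2\alpha)$. If $\|\med(z_1,\dots,z_k)-z\|>C_\alpha\eps$, then $\|z_j-z\|>\eps$ for more than $\alpha k$ indices $j$. In a Hilbert space one can take $C_\alpha=(1-\alpha)/\sqrt{1-2\alpha}$.
\end{lemma}

If $B\subset\X^n$ is invariant under permutations of the coordinates and $P^n(B)=e^{-h}$, then $\nu=P^n(\cdot\mid B)$ is exchangeable and $D(\nu\|P^n)=h$. We now collect some properties of such laws. For $(X_1,\dots,X_n)\sim\nu$ and $0\le i<n$, let $q_i$ be the conditional law of $X_{i+1}$ given $X_1,\dots,X_i$, and set
\[
D_i:=\E D(q_i\|P).
\]

\begin{lemma}\label{lem:pin}
Let $\nu$ be exchangeable with $D(\nu\|P^n)\le h<\infty$.
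\begin{enumerate}
\item[(a)] The sequence $(q_i)$ is a martingale, and $q_i$ is a symmetric function of $X_1,\dots,X_i$. For $i\le j<n$,
\[
D_j-D_i=\E D(q_j\|q_i),\qquad D_i\le\frac h{n-i}.
\]
\item[(b)] Let $m\le n/4$, and let $\nu_i$ be the conditional law of $(X_{i+1},\dots,X_{i+m})$ given $X_1,\dots,X_i$. There is $i<n/2$ such that $\E D(\nu_i\|q_i^m)\le4m^2h/n^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By exchangeability, $q_i$ is symmetric and is the conditional law of each of $X_{i+1},\dots,X_n$ given the first $i$ coordinates. This gives the martingale property. It also gives $D_i=\E\log\frac{dq_i}{dP}(X_{j+1})$, and subtracting this from $D_j=\E\log\frac{dq_j}{dP}(X_{j+1})$ proves the identity. Hence $D_i$ is nondecreasing. The chain rule gives $\sum_iD_i\le h$, so $(n-i)D_i\le h$.

(b) By the chain rule and (a), $\E D(\nu_i\|q_i^m)=\sum_{j=0}^{m-1}(D_{i+j}-D_i)$. Put $n_0=\lceil n/2\rceil$ and note that $n_0+m-2\le3n/4$. Telescoping yields
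\[
\frac1{n_0}\sum_{i=0}^{n_0-1}\sum_{j=0}^{m-1}(D_{i+j}-D_i)
\le\frac1{n_0}\sum_{j=0}^{m-1}jD_{n_0+m-2}\le\frac2n\cdot\frac{m^2}2\cdot\frac{4h}n.\qedhere
\]
\end{proof}

For a measurable $\varphi:\X^m\to[0,1]$ and a sequence $x$ of length at least $m$, let $U_\varphi(x)$ be the average of $\varphi(x_{i_1},\dots,x_{i_m})$ over all ordered $m$-tuples of distinct indices. The next bound takes over the role played by the binomial tail in \cite{M15}.

\begin{lemma}\label{lem:tail}
Assume that $Q^m\varphi\le p$ for all $Q$ with $D(Q\|P)\le r$, where $r>0$. Then for $n\ge4m$ and $u>0$,
\[
P^n(U_\varphi\ge p+u)\le\exp\Bigl(-\min\Bigl\{\frac{u^2n^2}{8m^2},\frac{unr}4\Bigr\}\Bigr).
\]
\end{lemma}

\begin{proof}
Suppose that $B=\{U_\varphi\ge p+u\}$ has probability $e^{-h}>0$. Let $\nu=P^n(\cdot\mid B)$ and take $i$ from Lemma \ref{lem:pin}(b), so that also $D_i\le2h/n$. By exchangeability, and then by the inequalities of Markov, Pinsker and Jensen,
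\begin{align*}
p+u\le\E_\nu U_\varphi&=\E_\nu\varphi(X_{i+1},\dots,X_{i+m})\\
&\le p+\nu\bigl(D(q_i\|P)>r\bigr)+\E_\nu\TV(\nu_i,q_i^m)\le p+\frac{2h}{nr}+\frac mn\sqrt{2h}.
\end{align*}
One of the last two terms is at least $u/2$, which gives the claimed lower bound on $h$.
\end{proof}

The last lemma of this section will be used when nothing is known about the neighbors of $P$. Let $\pi_N$ be the law of a random subset of $[N]$ that contains each element independently with probability $1/32$. For a set $J$ of indices, write $X_J=(X_i)_{i\in J}$.

\begin{lemma}\label{lem:thin}
Let $\X$ be finite, and let $\nu$ be an exchangeable law on $\X^{4N}$ with $D(\nu\|P^{4N})\le t$. One can construct on one probability space a sequence $X\sim\nu$, sets $J\subset I\subset[N]$ and symbols $Z_i$, $i\in I$, such that:
\begin{enumerate}
\item[(a)] $I\sim\pi_N$ and, given $I$, the $Z_i$ are i.i.d.\ with law $P$;
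\item[(b)] $Z_J=X_J$, and no symbol occurs in both $Z_J$ and $Z_{I\setminus J}$;
\item[(c)] $\E|I\setminus J|\le37t$;
\item[(d)] $D\bigl(\mathrm{Law}(X,J)\,\|\,\nu\otimes\pi_N\bigr)\le30t$.
\end{enumerate}
\end{lemma}

The proof is given in the Appendix.

\section{Boosting the confidence with overlapping subsamples}

We begin with estimation. Let $X_1,\dots,X_n$ be i.i.d.\ with law $P$, and let $T:\X^m\to\mathbb B$ be an estimator of $\mu\in\mathbb B$. Draw $k$ ordered $m$-tuples of distinct indices, uniformly and independently of each other and of the sample. Let $\hat\mu_j$ be the value of $T$ on the $j$th subsample, and set $\hat\mu:=\med(\hat\mu_1,\dots,\hat\mu_k)$.

\begin{theorem}\label{th:median}
Let $0<p<\beta<\alpha<1/2$, $r>0$ and $n\ge4m$. Assume that
\begin{equation}\label{eq:weak}
Q^m(\|T-\mu\|>\eps)\le p\quad\text{whenever }D(Q\|P)\le r.
\end{equation}
Then
\[
\Pr(\|\hat\mu-\mu\|>C_\alpha\eps)\le e^{-2k(\alpha-\beta)^2}
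+\exp\Bigl(-\min\Bigl\{\frac{(\beta-p)^2n^2}{8m^2},\frac{(\beta-p)nr}4\Bigr\}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $\varphi=\one\{\|T-\mu\|>\eps\}$. Given the sample, the number of indices $j$ with $\|\hat\mu_j-\mu\|>\eps$ is binomial with parameters $k$ and $U_\varphi$. By Lemma \ref{lem:median}, it exceeds $\alpha k$ whenever $\|\hat\mu-\mu\|>C_\alpha\eps$. On $\{U_\varphi<\beta\}$, Hoeffding's inequality bounds the conditional probability of this by the first term. Lemma \ref{lem:tail} bounds $\Pr(U_\varphi\ge\beta)$ by the second.
\end{proof}

\begin{remark}
For fixed $p,\beta,\alpha$, confidence $1-e^{-t}$ costs $O(m\sqrt t+t/r)$ observations and $O(t)$ evaluations of $T$. Theorem 3.1 of \cite{M15} assumes \eqref{eq:weak} only for $Q=P$, and uses the same number of evaluations on $O(mt)$ observations. In both cases the estimator does not need to know $\eps$.
\end{remark}

We turn to tests. From now on in this section, $|\X|=K\ge2$. For two classes of distributions, let $n(\cP_0,\cP_1;\delta)$ be the least sample size for which a randomized test accepts every $P\in\cP_0$ and rejects every $P\in\cP_1$, each with probability at least $1-\delta$. Put
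\[
\cP_1^\gamma:=\{Q:\TV(Q,P)\le\gamma\text{ for some }P\in\cP_1\}.
\]

\begin{theorem}\label{th:test}
Let $t\ge1$ and $0<\gamma<1$. Then
\begin{equation}\label{eq:main}
n(\cP_0,\cP_1;e^{-t})\le C\Bigl(n(\cP_0,\cP_1^\gamma;1/3)\sqrt s+\frac s{\gamma^2}\Bigr)
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(a)] $\cP_0$ and $\cP_1$ are label-invariant, and $s=t$;
\item[(b)] $\cP_0$ and $\cP_1$ are arbitrary, and $s=t\sqrt{\log(K+1)}$.
\end{enumerate}
\end{theorem}

Claims (1) and (2) of the Introduction follow by taking $\cP_0=\Pi$, $\cP_1=\{P:\TV(P,\Pi)>\eps\}$ and $\gamma=\eps/2$. Note that the null hypothesis is not enlarged.

\begin{proof}
A majority vote over a constant number of repetitions gives $m\le Cn(\cP_0,\cP_1^\gamma;1/3)$ and an acceptance probability $\varphi:\X^m\to[0,1]$ such that
\begin{equation}\label{eq:base}
P^m\varphi\ge0.99\quad(P\in\cP_0),\qquad P^m\varphi\le0.01\quad(P\in\cP_1^\gamma).
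\end{equation}
In case (a) we average $\varphi$ over all permutations of the alphabet. This preserves \eqref{eq:base} and makes $\varphi$ invariant under relabeling. In case (b) put $\Lambda=\log(K+1)>1$. If $t<\sqrt\Lambda$, then $t\le\sqrt s$ and the usual majority vote proves \eqref{eq:main}. So we assume $t\ge\sqrt\Lambda$ in case (b).

With a sufficiently large absolute constant $C_0$, set
\[
N=\bigl\lceil C_0(m\sqrt s+s/\gamma^2)\bigr\rceil,\qquad d_0=\lceil400t\rceil,\qquad
a_0=\begin{cases}d_0&\text{in case (a)},\\ \lceil t/\sqrt\Lambda\,\rceil&\text{in case (b)}.\end{cases}
\]
In particular $N/128\ge\max\{4m,3d_0/\gamma\}$.

\medskip\noindent\emph{Step 1: the test.}
Let $y\in\X^\ell$. A \emph{patch} for $y$ is a pair $(d,A)$, where $d\in\{0,\dots,d_0\}$ and $A$ is a multiset of $\min\{d,a_0\}$ symbols. In case (a) we also require that no symbol of $A$ occurs in $y$. Put $w=d/(\ell+d)$. Define $\varphi_{d,A}(x_1,\dots,x_m)$ as the expected value of $\varphi$ after each $x_i$ is replaced, independently with probability $w$, by a uniform draw from $A$. For $d=0$ this is $\varphi$. If $P_A$ is the empirical law of $A$, then
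\begin{equation}\label{eq:mix}
Q^m\varphi_{d,A}=\bigl((1-w)Q+wP_A\bigr)^m\varphi.
\end{equation}
Call $y$ \emph{plausible} if $\ell\ge N/128$ and $U_{\varphi_{d,A}}(y)\ge1/2$ for some patch for $y$.

For $x\in\X^{4N}$, let $V(x)$ be the probability that $(x_{\sigma(i)})_{i\in J}$ is plausible, where $\sigma$ is a uniform permutation of $[4N]$ and $J\sim\pi_N$ is independent of it. The test takes $4N$ observations and accepts if and only if
\[
V(X_1,\dots,X_{4N})\ge e^{-70t}.
\]

\medskip\noindent\emph{Step 2: the null hypothesis.}
Let $P\in\cP_0$, and suppose that the symmetric event $B=\{V<e^{-70t}\}$ has probability greater than $e^{-t}$. Apply Lemma \ref{lem:thin} to $\nu=P^{4N}(\cdot\mid B)$. With probability at least $0.7$,
\begin{equation}\label{eq:good}
|I|\ge N/64,\qquad d:=|I\setminus J|\le d_0,\qquad U_\varphi(Z_I)\ge0.9.
\end{equation}
Indeed, the first condition fails with probability at most $128/N\le0.1$ by Chebyshev's inequality. The second fails with probability at most $0.1$ by Markov's inequality. Given any $I$ with $|I|\ge N/64$, so does the third, since $U_\varphi(Z_I)$ then has mean at least $0.99$.

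We claim that \eqref{eq:good} makes $X_J=Z_J$ plausible. Its length is at least $N/64-d_0\ge N/128$. If $d=0$ we are done. Otherwise put $a=\min\{d,a_0\}$, choose $a$ indices of $I\setminus J$ uniformly without replacement, and let $A$ consist of the corresponding $Z_i$. By Lemma \ref{lem:thin}(b), $(d,A)$ is a patch for $X_J$, and $w=d/|I|$.

Both $U_\varphi(Z_I)$ and $\E_AU_{\varphi_{d,A}}(X_J)$ are averages of $\varphi(Z_{i_1},\dots,Z_{i_m})$ over a random tuple of indices from $I$. Consider the pattern of positions whose index lies in $I\setminus J$. In the first average it comes from $m$ draws without replacement from an urn with $|I|$ balls of two colors. In the second it comes from $m$ draws with replacement from the same urn. These two laws are within total variation distance $4m/|I|$ \cite[Theorem 4]{DF}. Given the pattern, and given that no index is repeated, the second tuple has the same law as the first, by symmetry. A repetition has probability at most $\binom m2w^2/a$. In both cases of the theorem, $d^2/a\le\max\{d_0,d_0^2/a_0\}\le401^2s$. Therefore
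\[
\bigl|U_\varphi(Z_I)-\E_AU_{\varphi_{d,A}}(X_J)\bigr|\le\frac{4m}{|I|}+\frac{m^2d^2}{2a|I|^2}
\le C\Bigl(\frac mN+\frac{m^2s}{N^2}\Bigr)\le0.4
\]
for large $C_0$. Some choice of $A$ thus gives a value of at least $1/2$, and the claim follows.

So the event $\{X_J\text{ is plausible}\}$ has probability at least $1/2$ under the law of $(X,J)$. Under $\nu\otimes\pi_N$ its probability is $\E_\nu V<e^{-70t}$, because $\nu$ is exchangeable. The data processing inequality and Lemma \ref{lem:thin}(d) give $30t\ge35t-\log2$, a contradiction.

\medskip\noindent\emph{Step 3: the alternative, for a fixed patch.}
Let $P\in\cP_1$. The expectation of $V$ is the probability that an i.i.d.\ sample of an independent random length is plausible. By Markov's inequality, it suffices to prove that
\begin{equation}\label{eq:goal}
\Pr(Y\text{ is plausible})\le e^{-71t}\qquad\text{for }Y\sim P^\ell,\quad\ell\ge N/128.
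\end{equation}
Fix $\ell$, a pair $(d,A)$, and a law $P'$ with $\TV(P',P)\le\gamma/3$. If $D(Q\|P')\le2\gamma^2/9$, then $\TV(Q,P')\le\gamma/3$. Since also $w\le\gamma/3$, the mixture in \eqref{eq:mix} belongs to $\cP_1^\gamma$, and $Q^m\varphi_{d,A}\le0.01$. Lemma \ref{lem:tail} yields
\begin{equation}\label{eq:fixed}
(P')^\ell\bigl(U_{\varphi_{d,A}}\ge1/2\bigr)\le e^{-cC_0s},
\end{equation}
where $c$ does not depend on $C_0$.

In case (b) we have $a_0\Lambda\le2s$, so there are at most $(d_0+1)(K+1)^{a_0}\le e^{403s}$ patches. A union bound with $P'=P$ proves \eqref{eq:goal}.

\medskip\noindent\emph{Step 4: the union bound in case (a).}
Say that a symbol is \emph{missed} if it does not occur in $Y$, and let $u_x=(1-P(x))^\ell$. If $\sum_xu_x<2d_0$, put $\X_0=\X$. Otherwise choose $\X_0\subset\X$ with $2d_0\le\sum_{x\in\X_0}u_x\le2d_0+1$. We discard two events.

The first, considered only in the latter situation, is that fewer than $d_0$ symbols of $\X_0$ are missed. Indicators of empty cells in a multinomial sample are negatively associated, so the Chernoff bounds apply to their sum \cite{DR}. This event therefore has probability at most $e^{-2d_0/8}\le e^{-100t}$.

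The second is that all symbols of some set $S$ with $|S|\le d_0$ and $P(S)>\gamma/3$ are missed. In such a set, the symbols with $P(x)>\gamma/(6d_0)$ carry mass more than $\gamma/6$. The alphabet has at most $6d_0/\gamma$ such symbols. Hence this event has probability at most $2^{6d_0/\gamma}e^{-\ell\gamma/6}\le e^{-100t}$ for large $C_0$.

Suppose that neither event occurs and that $Y$ is plausible with patch $(d,A)$. The support $S$ of $A$ consists of at most $d_0$ missed symbols. Since $\varphi$ is invariant under relabeling, applying to $A$ a permutation of the missed symbols does not change $U_{\varphi_{d,A}}(Y)$. We may thus assume that $S\subset\X_0$. Moreover, $P(S)\le\gamma/3$.

Now fix a set $S$ with these two properties. It is the support of $\binom{d_0}{|S|}\le2^{d_0}$ multisets of size at most $d_0$, and $d=|A|$ in case (a). It is missed with probability $(1-P(S))^\ell\le\prod_{x\in S}u_x$. Conditionally on this, $Y$ is an i.i.d.\ sample from $P'=P(\cdot\mid S^c)$, to which \eqref{eq:fixed} applies. Summing over $S$, we obtain
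\[
\Pr(Y\text{ is plausible})\le2e^{-100t}+2^{d_0}e^{-cC_0t}\prod_{x\in\X_0}(1+u_x)
\le2e^{-100t}+e^{3d_0+1-cC_0t}.
\]
For large $C_0$ this proves \eqref{eq:goal}.
\end{proof}

\section{Examples}

The first three subsections apply the theorems to specific problems. The fourth shows that part (b) of Theorem \ref{th:test} is sharp. We make no attempt to optimize constants.

\subsection{Lipschitz functionals}

Let $\mu(P)\in\mathbb B$ satisfy $\|\mu(P)-\mu(Q)\|\le\TV(P,Q)$. Examples are the distance from $P$ to an arbitrary property and, on a finite alphabet, the sorted vector of probabilities in the norm $\frac12\|\cdot\|_1$.

\begin{corollary}
Suppose that an estimator based on $m$ observations has error at most $\eps\in(0,1]$ with probability at least $0.9$, for every $P$. Then for $t\ge1$, $n\ge C(m\sqrt t+t/\eps^2)$ and $k\ge Ct$,
\[
\Pr\bigl(\|\hat\mu-\mu(P)\|>6\eps\bigr)\le e^{-t}.
\]
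\end{corollary}

\begin{proof}
By Pinsker's inequality, \eqref{eq:weak} holds with $r=2\eps^2$, $p=0.1$ and accuracy $2\eps$. Apply Theorem \ref{th:median} with $\beta=1/5$ and $\alpha=1/4$, for which $C_\alpha=3$.
\end{proof}

\subsection{Identity and generalized uniformity}

In this subsection and the next, $\X=[K]$ and $n_*=n_*(K,\eps,t)$ is given by \eqref{eq:nstar}. Write $\chi^2(P\|Q)=\sum_xP(x)^2/Q(x)-1$. The following statement contains the upper bound of \cite{DGPP}.

\begin{corollary}\label{cor:chi}
There is $c_0\in(0,1)$ such that, for any known $Q$ and any $t\ge1$, $Cn_*$ observations suffice to distinguish $\chi^2(P\|Q)\le c_0\eps^2$ from $\TV(P,Q)>\eps$ with error probability $e^{-t}$.
\end{corollary}

\begin{proof}
At error probability $1/3$, $C\sqrt K/\eps^2$ observations distinguish $\chi^2\le c\eps^2$ from $\TV>\eps/2$ \cite[Theorem 2]{ADK}. If $Q$ is uniform, both hypotheses are label-invariant and Theorem \ref{th:test}(a) applies. For general $Q$, Goldreich \cite{G} constructed a Markov kernel from $[K]$ to $[6K]$ which maps $Q$ to the uniform law, and maps laws $\eps$-far from $Q$ to laws $\eps/3$-far from uniform. A Markov kernel does not increase $\chi^2$.
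\end{proof}

To check optimality we use Paninski's construction \cite{P}. Let $K$ be even and $0<\zeta\le1/2$. For $\sigma\in\{-1,1\}^{K/2}$, let $P_\sigma$ give the masses $(1+\zeta\sigma_j)/K$ and $(1-\zeta\sigma_j)/K$ to $2j-1$ and $2j$. The next lemma is a form of the lower bound in \cite{DGPP}.

\begin{lemma}\label{lem:pan}
If $\cP_0$ contains the uniform law, $\cP_1$ contains every $P_\sigma$, and $t\ge3$, then $n(\cP_0,\cP_1;e^{-t})\ge cn_*(K,\zeta,t)$.
\end{lemma}

\begin{proof}
Let $f$ be the density of a mixture of the $P_\sigma^n$ with respect to the uniform law on $[K]^n$. If a test with error $e^{-t}$ exists, the Cauchy--Schwarz inequality gives $1/4\le e^{-t}\E f^2$, so $\log\E f^2\ge t/2$. For a single $\sigma$ we have $\E f^2=(1+\zeta^2)^n$. For the uniform mixture, with independent uniform $\sigma,\sigma'$,
\[
\E f^2=\E\Bigl(1+\frac{2\zeta^2}K\sum_j\sigma_j\sigma_j'\Bigr)^n\le\exp(n^2\zeta^4/K).
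\]
These two choices give the two terms of $n_*$.
\end{proof}

\begin{corollary}
Let $\Pi$ consist of the distributions that are uniform on some subset of $[K]$. Then
\[
n_\Pi(\eps,e^{-t})\le C\bigl(K^{2/3}\eps^{-4/3}\sqrt t+n_*\bigr),\qquad t\ge1.
\]
If $K$ is even, $t\ge3$ and $\eps\le\min\{K^{-1/4},1/10\}$, then $n_\Pi(\eps,e^{-t})$ is of order $n_*$.
\end{corollary}

\begin{proof}
By \cite{DKS}, $n_\Pi(\eps,1/3)\le C(K^{2/3}\eps^{-4/3}+\sqrt K\eps^{-2})$, and the second term dominates when $\eps\le K^{-1/4}$. Theorem \ref{th:test}(a) gives the upper bounds. On each pair $\{2j-1,2j\}$, a member of $\Pi$ either is constant or takes the value zero, so it differs there from $P_\sigma$ by at least $\zeta/K$ in $\ell_1$. Thus $\TV(P_\sigma,\Pi)\ge\zeta/4$, and Lemma \ref{lem:pan} applies with $\zeta=5\eps$.
\end{proof}

\subsection{Shape constraints}

The approach of Acharya, Daskalakis and Kamath \cite{ADK} reduces the testing of shape constraints to the problem in Corollary \ref{cor:chi}. We can now use it at high confidence.

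\begin{corollary}
Let $K\ge6$ be even, $\eps\le1/26$ and $t\ge3$. Then $n_\Pi(\eps,e^{-t})$ is of order $n_*$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\Pi$ is any class of unimodal distributions containing the uniform one (for example, the log-concave class), and $t\ge\eps^{-2}\log^2(K/\eps)$;
\item[(b)] $\Pi$ is the class of nonincreasing distributions, and $\eps\ge K^{-1/7}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Any three consecutive pairs contain points $x<y<z$ with $P_\sigma(x)=P_\sigma(z)=P_\sigma(y)+2\zeta/K$. A unimodal function differs from $P_\sigma$ on these points by at least $2\zeta/K$ in $\ell_1$. Hence $\TV(P_\sigma,\Pi)\ge\lfloor K/6\rfloor\zeta/K\ge\zeta/12$. Lemma \ref{lem:pan} with $\zeta=13\eps$ gives the lower bound.

For the upper bound, suppose that we have a list of at most $e^{Ct}$ distributions with the following property: if $P\in\Pi$, then with probability at least $1-e^{-t}/2$ some member $Q$ satisfies $\chi^2(P\|Q)\le c_0\eps^2/4$. Remove the members at distance more than $\eps/2$ from $\Pi$; such a $Q$ is not removed. On one fresh sample, run the test of Corollary \ref{cor:chi} at distance $\eps/2$ for every remaining member, and accept if one of these tests accepts. By a union bound, $Cn_*$ observations give error probability $e^{-t}$.

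(a) Put $\rho=c_0\eps^2/8$. Round each $P(x)$ up to the grid $\{(\rho/K)(1+\rho)^j:j\ge0\}$. This gives a unimodal function $v\ge P$ of total mass at most $1+2\rho$, and its normalization $Q$ satisfies $\chi^2(P\|Q)\le2\rho$. The function $v$ is determined by $C\rho^{-1}\log(K/\rho)$ superlevel sets, each of which is an interval. So the logarithm of the number of possible $Q$ is at most $C\eps^{-2}\log^2(K/\eps)\le Ct$.

(b) By (a), we may assume that $t<\eps^{-2}\log^2(K/\eps)$. For nonincreasing $P$, the estimator of \cite[Section 5]{ADK} uses $C\eps^{-4}\log K$ observations and achieves $\chi^2(P\|Q)\le c_0\eps^2/4$ with probability at least $2/3$. We obtain the list from $Ct$ independent runs. Since $t\eps^{-4}\log^2K\le CK^{6/7}\log^4K\le CK$, these runs use at most $C\sqrt{Kt}/\eps^2$ observations.
\end{proof}

\subsection{A property that requires the logarithmic factor}

\begin{theorem}\label{th:lower}
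There is an absolute constant $C$ with the following property. Let $b\ge C$ and $C\le M\le e^{b/10}$ be integers, and put $t=M\sqrt b$. Then there is a property $\Pi$ on $K$ symbols, where $2^{\lfloor b/10\rfloor}\le K\le2^b$, such that
\[
n_\Pi(1/20,1/3)\le C\sqrt{Mb},\qquad n_\Pi(1/10,e^{-t})\ge Mb/100.
\]
\end{theorem}

Here $s=t\sqrt{\log(K+1)}$ is of order $Mb$. Thus \eqref{eq:main} is attained up to a constant factor, and it becomes false if $s$ is replaced by a quantity of smaller order. The examples cover the range from $t\asymp\sqrt{\log K}$ to a power of $K$. For bounded $M$ they show that the ordinary majority vote can be optimal.

The construction hides a certificate of membership in a part of the distribution with small mass. This idea is borrowed from Fischer and Fortnow \cite{FF}; certificates in distribution testing were studied by Chiesa and Gur \cite{CG}.

\begin{proof}
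The binary entropy of $1/10$ is less than $0.47$. By the Gilbert--Varshamov bound, for large $b$ there is a binary linear code of length $b$, dimension at least $b/2$ and minimum distance greater than $b/10$. Let $\cC$ be its dual. Then $|\cC|\le2^{b/2}$, and any $\lfloor b/10\rfloor$ coordinates of a uniform element of $\cC$ are independent fair bits.

Put $L=Mb$ and $\eta=b^{-1/2}$. The alphabet consists of \emph{data symbols} $(i,j,y)\in[M]\times[b]\times\{0,1\}$ and \emph{keys} $(i,v)\in[M]\times\cC$. Its size satisfies the stated bounds. For a binary $M\times b$ matrix $\theta$, let $G_\theta$ be uniform on the $L$ symbols $(i,j,\theta_{ij})$. If every row $\theta_i$ lies in $\cC$, let $H_\theta$ be uniform on the $M$ keys $(i,\theta_i)$. Define
\[
\Pi=\{P_\theta:=(1-\eta)G_\theta+\eta H_\theta:\ \theta\in\cC^M\}.
\]

\emph{Lower bound.} Suppose that a test with $n\le L/100$ observations has error probability at most $e^{-t}$. The fraction of binary matrices within Hamming distance $L/10$ of $\cC^M$ is at most $2^{L/2+0.47L-L}=2^{-0.03L}$. For every other $\theta$, the law $G_\theta$ puts mass more than $1/10$ outside the support of each member of $\Pi$, so it belongs to the alternative.

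Compare $n$ observations from $G_\theta$ when $\theta$ is uniform over all binary matrices and when it is uniform over $\cC^M$. The positions $(i,j)$ have the same law in both experiments. Given the positions, so do the observed bits, unless some row is sampled more than $b/10$ times. By the Chernoff bound, this has probability at most $M(e/10)^{b/10}\le e^{-0.03b}$. It follows that, for some $\theta\in\cC^M$, the test rejects under $G_\theta^n$ with probability at least $1/2$. Under $P_\theta^n$ it then rejects with probability at least
\[
\tfrac12(1-\eta)^n\ge\tfrac12e^{-2\eta n}\ge\tfrac12e^{-t/50}>e^{-t},
\]
a contradiction.

\emph{Upper bound.} Write the unknown law as $P=(1-\kappa)G+\kappa H$, where $G$ is supported on data symbols and $H$ on keys. A data symbol $(i,j,y)$ and a key $(i,v)$ from the same row \emph{conflict} if $v_j\ne y$. Put $\rho=1/1000$ and $\lambda=1000\sqrt M$. We perform three checks on fresh observations and accept if all of them pass.
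\begin{enumerate}
\item[(i)] Test $\kappa=\eta$ against $\kappa\notin[\eta/2,2\eta]$.
\item[(ii)] Test the $(i,j)$-marginal of $G$ and the $i$-marginal of $H$ for uniformity at distance $\rho$.
\item[(iii)] Draw independent $\mathrm{Poisson}(\lambda)$ numbers of observations from $G$ and from $H$, and check that there is no conflict.
\end{enumerate}
Each test in (i) and (ii) is run at error probability $0.01$. By Chebyshev's inequality, (i) needs $O(1/\eta)$ observations. By \eqref{eq:nstar}, (ii) needs $O(\sqrt L)$ draws from $G$ and $O(\sqrt M)$ draws from $H$. If $\kappa\in[\eta/2,2\eta]$, then $C(\sqrt L+\sqrt M/\eta)=2C\sqrt L$ observations from $P$ supply all draws for (ii) and (iii) with probability at least $0.99$. We reject if they do not. Every member of $\Pi$ is accepted with probability at least $0.96$.

Now let $\TV(P,\Pi)>1/20$. We may assume that $\kappa\in[\eta/2,2\eta]$ and that both marginals are within $\rho$ of uniform, since otherwise (i) or (ii) rejects with probability at least $0.99$. Call a row \emph{light} if its mass under $G$ or under $H$ is below $1/(2M)$. There are at most $4\rho M$ light rows. Call any other row \emph{bad} if independent draws from $G$ and $H$, conditioned on that row, conflict with probability greater than $1/100$.

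Suppose that at most $M/100$ rows are bad. In each row that is neither light nor bad, choose a codeword $\theta_i$ that conflicts with at most a $1/100$ fraction of the $G$-mass of the row. Choose arbitrary codewords in the other rows. The light and bad rows have $G$-mass at most $5\rho+1/100$, so $G(y\ne\theta_{ij})\le5\rho+2/100$. Hence $\TV(G,G_\theta)\le6\rho+2/100$ and $\TV(P,P_\theta)\le0.026+3\eta\le1/20$, a contradiction.

Thus more than $M/100$ rows are bad. In (iii) the rows are independent, and $\lambda\le2M$ for large $M$. Each bad row produces a conflict with probability at least
\[
\frac{(1-e^{-\lambda/(2M)})^2}{100}\ge\frac{\lambda^2}{1600M^2}=\frac{625}M.
\]
So (iii) passes with probability at most $e^{-6}$.
\end{proof}

\section{Final remarks}

Theorem \ref{th:test} is sharp as a statement about all properties: part (a) is attained by uniformity testing, and part (b) by Theorem \ref{th:lower}. An individual property may well admit a smaller dependence on $t$. In the examples of Theorem \ref{th:lower} the two terms of \eqref{eq:main} are of the same order, and we have not shown that each is needed separately in case (b).

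The estimator of Theorem \ref{th:median} makes only $O(t)$ calls to the base procedure. The test of Theorem \ref{th:test} searches over patches and evaluates an exponentially small probability, and we make no claim about its running time. We do not know whether \eqref{eq:question} can be achieved for all label-invariant properties with a number of calls to the base test that is polynomial in $t$.

\appendix
\section*{Appendix: Proof of Lemma \ref{lem:thin}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We may assume that $P(x)>0$ for all $x$. We use the notation of Lemma \ref{lem:pin} with $n=4N$ and $h=t$. Recall that $D(Q\|P)=\sum_xP(x)\Phi(Q(x)/P(x))$, where $\Phi(u)=u\log u-u+1$. The function $\Phi$ is nonnegative and decreases on $[0,1]$, with $\Phi(1/4)>2/5$ and $\Phi(1/2)>1/7$.

\medskip\noindent\emph{Step 1: symbols that become scarce.}
Define the stopping times
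\[
\tau_x=\min\{i\ge0:q_i(x)<P(x)/8\},\qquad\min\emptyset=\infty.
\]
Let $R_i(x)$ be the number of occurrences of $x$ among $X_1,\dots,X_i$. We claim that
\begin{align}
\Delta&:=\sum_xP(x)\Pr(\tau_x<N)\le2t/N,\label{eq:Delta}\\
W&:=\sum_x\min\{1,NP(x)\}\,\E\bigl[R_{\tau_x}(x);\,\tau_x<N\bigr]\le36t.\label{eq:W}
\end{align}
Let $N\le j\le2N$. On $\{\tau_x<N\}$, the martingale property and Markov's inequality give
\begin{equation}\label{eq:persist}
\Pr\bigl(q_j(x)<P(x)/4\mid X_1,\dots,X_{\tau_x}\bigr)\ge1/2.
\end{equation}
Taking $j=N$, we get
\[
\Delta\le2\,\E\sum_xP(x)\one\{q_N(x)<P(x)/4\}\le5D_N\le\frac{5t}{3N},
\]
which proves \eqref{eq:Delta}.

Next choose $j\in\{N+1,\dots,2N\}$ with $D_j-D_{j-1}\le D_{2N}/N$. By \eqref{eq:persist}, and then by exchangeability and the symmetry of $q_j$,
\begin{align*}
W&\le2\sum_x\min\{1,NP(x)\}\,\E\bigl[R_j(x);\,q_j(x)<P(x)/4\bigr]\\
&=2j\,\E\bigl[\min\{1,NP(X_j)\};\,q_j(X_j)<P(X_j)/4\bigr].
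\end{align*}
We split the last expectation according to the size of $q_{j-1}(X_j)$. First,
\[
\Pr\bigl(q_{j-1}(X_j)<P(X_j)/2\bigr)\le\tfrac12\,\E\sum_xP(x)\one\{q_{j-1}(x)<P(x)/2\}\le4D_{2N}.
\]
Second, if $q_{j-1}(X_j)\ge P(X_j)/2$ and $q_j(X_j)<P(X_j)/4$, then
\[
D(q_j\|q_{j-1})\ge q_{j-1}(X_j)\,\Phi(1/2)\ge P(X_j)/14.
\]
By Lemma \ref{lem:pin}(a),
\[
W\le4N\bigl(4D_{2N}+14N(D_j-D_{j-1})\bigr)\le72ND_{2N}\le36t.
\]

\medskip\noindent\emph{Step 2: rejection sampling.}
For $i\in[N]$ let $B_i=\{x:\tau_x<i\}$. This set is determined by $X_1,\dots,X_{i-1}$, and $q_{i-1}(x)\ge P(x)/8$ for $x\notin B_i$. Given $X$, generate pairs $(\omega_i,Z_i)$ independently for $i\in[N]$, as follows. The variable $\omega_i$ is Bernoulli with parameter
\[
\beta_i=\frac{P(X_i)}{16\,q_{i-1}(X_i)}\le\frac12\quad\text{if }X_i\notin B_i,\qquad\beta_i=0\quad\text{if }X_i\in B_i.
\]
If $\omega_i=1$, set $Z_i=X_i$. If $\omega_i=0$, let $Z_i$ equal $x\in B_i$ with probability $P(x)/(15+P(B_i))$, and let it be a blank symbol $\perp$ with the remaining probability.

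Given the history $(X_l,\omega_l,Z_l)_{l<i}$, the law of $X_i$ is still $q_{i-1}$. So $\omega_i=0$ with conditional probability $(15+P(B_i))/16$, and $Z_i=x$ with conditional probability $P(x)/16$ for every $x\in\X$. Thus $Z_i$ is independent of the history and has law $\frac1{16}P+\frac{15}{16}\delta_\perp$.

Call $x\in\X$ \emph{spoiled} if $Z_i=x$ for some $i$ with $\tau_x<i\le N$. Let $S$ be the set of all $i\in[N]$ for which $Z_i$ is spoiled. Take fair bits $\xi_1,\dots,\xi_N$, independent of each other and of everything else, and define
\[
I=\{i:Z_i\ne\perp,\ \xi_i=1\},\qquad J=I\setminus S.
\]
Property (a) is immediate. If $Z_i\ne\perp$ and $\omega_i=0$, then $Z_i$ is spoiled. Hence $\omega_i=1$ and $Z_i=X_i$ for $i\in J$. All symbols in $Z_{I\setminus J}$ are spoiled and none in $Z_J$ is. This proves (b).

The expected number of indices $i>\tau_x$ with $Z_i=x$ is at most $NP(x)\Pr(\tau_x<N)/16$. The number of indices $i\le\tau_x$ with $Z_i=x$ is at most $R_{\tau_x}(x)$. Given the history up to $\tau_x<N$, the symbol $x$ becomes spoiled with probability at most $\min\{1,NP(x)\}$. By \eqref{eq:Delta} and \eqref{eq:W},
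\[
\E|I\setminus J|\le\E|S|\le N\Delta/16+W\le37t,
\]
which is (c).

\medskip\noindent\emph{Step 3: the divergence.}
Put $\xi_i'=\xi_i\one\{i\notin S\}$, so that $J=\{i:\omega_i\xi_i'=1\}$. By data processing, it suffices to bound the divergence of the law of $(X,\omega,\xi')$ from $\nu\otimes\mathrm{Ber}(1/16)^N\otimes\mathrm{Ber}(1/2)^N$. Given $(X,\omega,Z)$, the divergence of the law of $\xi'$ from $\mathrm{Ber}(1/2)^N$ equals $|S|\log2$. By the chain rule and convexity, the total is at most
\begin{equation}\label{eq:cost}
\sum_{i=1}^N\E D\bigl(\mathrm{Ber}(\beta_i)\,\|\,\mathrm{Ber}(1/16)\bigr)+\E|S|\log2.
\end{equation}
On $\{X_i\notin B_i\}$, bound the Bernoulli divergence by the corresponding $\chi^2$-divergence $(16\beta_i-1)^2/15$. Given $X_1,\dots,X_{i-1}$, and with $q=q_{i-1}$, this event contributes at most
\[
\sum_{x\notin B_i}\frac{(P(x)-q(x))^2}{15\,q(x)}
\le\frac{(1+\sqrt8)^2}{15}\sum_x\bigl(\sqrt{P(x)}-\sqrt{q(x)}\bigr)^2\le D(q\|P).
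\]
The expectations of these terms sum to at most $t$. On $\{X_i\in B_i\}$ the divergence is $\log(16/15)<1$, and optional stopping gives
\[
\Pr(X_i\in B_i)=\sum_x\E\bigl[q_{i-1}(x);\,\tau_x<i\bigr]=\sum_x\E\bigl[q_{\tau_x}(x);\,\tau_x<i\bigr]\le\Delta/8.
\]
Thus \eqref{eq:cost} is at most $t+t/4+37t\log2\le30t$, which proves (d).\qed

\begin{thebibliography}{99}\small
\bibitem{ADK} J. Acharya, C. Daskalakis and G. Kamath. Optimal testing for properties of distributions. \emph{NeurIPS}, 2015. arXiv:1507.05952.
\bibitem{AMS} N. Alon, Y. Matias and M. Szegedy. The space complexity of approximating the frequency moments. \emph{STOC}, 1996.
\bibitem{BGK} M. Berta, L. Gavalakis and I. Kontoyiannis. A third information-theoretic approach to finite de Finetti theorems. \emph{ISIT}, 2024.
\bibitem{BLMT} G. Blanc, J. Lange, A. Malik and L.-Y. Tan. On the power of adaptivity in statistical adversaries. \emph{COLT}, 2022.
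\bibitem{BV} G. Blanc and G. Valiant. Adaptive and oblivious statistical adversaries are equivalent. arXiv:2410.13548.
\bibitem{CG} A. Chiesa and T. Gur. Proofs of proximity for distribution testing. \emph{ITCS}, 2018.
\bibitem{Cs} I. Csisz\'ar. Sanov property, generalized $I$-projection and a conditional limit theorem. \emph{Ann. Probab.} 12 (1984), 768--793.
\bibitem{DF} P. Diaconis and D. Freedman. Finite exchangeable sequences. \emph{Ann. Probab.} 8 (1980), 745--764.
\bibitem{DGKPP} I. Diakonikolas, T. Gouleakis, D. M. Kane, J. Peebles and E. Price. Optimal testing of discrete distributions with high probability. \emph{STOC}, 2021. arXiv:2009.06540.
\bibitem{DGPP} I. Diakonikolas, T. Gouleakis, J. Peebles and E. Price. Sample-optimal identity testing with high probability. \emph{ICALP}, 2018. arXiv:1708.02728.
\bibitem{DKS} I. Diakonikolas, D. M. Kane and A. Stewart. Sharp bounds for generalized uniformity testing. \emph{NeurIPS}, 2018. arXiv:1709.02087.
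\bibitem{DR} D. Dubhashi and D. Ranjan. Balls and bins: a study in negative dependence. \emph{Random Structures Algorithms} 13 (1998), 99--124.
\bibitem{FF} E. Fischer and L. Fortnow. Tolerant versus intolerant testing for Boolean properties. \emph{Theory Comput.} 2 (2006), 173--183.
\bibitem{G} O. Goldreich. The uniform distribution is complete with respect to testing identity to a fixed distribution. ECCC report, 2016.
\bibitem{H} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.
\bibitem{HM} D. Huang and S. Meyn. Generalized error exponents for small sample universal hypothesis testing. \emph{IEEE Trans. Inform. Theory} 59 (2013), 8157--8181.
\bibitem{LCB} P. Laforgue, S. Cl\'emen\c con and P. Bertail. On medians of (randomized) pairwise means. \emph{ICML}, 2019.
\bibitem{M15} S. Minsker. Geometric median and robust estimation in Banach spaces. \emph{Bernoulli} 21 (2015), 2308--2335.
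\bibitem{M22} S. Minsker. U-statistics of growing order and sub-Gaussian mean estimators with sharp constants. arXiv preprint, 2022.
\bibitem{Mo} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19 (2008), 385--403.
\bibitem{NY} A. Nemirovski and D. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{P} L. Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Trans. Inform. Theory} 54 (2008), 4750--4755.
\bibitem{QYLY} H. Qian, D. Ying, H. Lam and W. Yin. Subsampled ensemble can improve generalization tail exponentially. arXiv:2405.14741.
\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\end{thebibliography}

\end{document}
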